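\documentclass{article}
\usepackage[left=3cm,right=3cm,top=2.6cm,bottom=3.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zbar}{\overline{\mathbb{Z}}}
\newcommand{\YD}{\mathcal{Y}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\chr}{\operatorname{char}}

\title{Nichols algebras, double duals, and cyclotomic Hilbert series}
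\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hilbert series of the known finite-dimensional Nichols algebras over groups are products of cyclotomic polynomials, even where no Poincar\'e--Birkhoff--Witt theorem is available to explain this. We prove that such a factorization always exists, for every group and every field, and also for Nichols algebras over any finite-dimensional Hopf algebra. Graded characters of finite groups and multigraded Hilbert series factor as well. These results follow from one theorem: the Hilbert series of a graded Hopf algebra with finite-dimensional components has no zero in the part of the open unit disc where it converges. To prove it, we use the isomorphism between the regular module and its double dual to rotate tensor powers, and we compute the trace of this rotation from Verma modules.
\end{abstract}

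\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Nichols algebras are the building blocks of pointed Hopf algebras, and they include the positive parts of small quantum groups. Every Yetter--Drinfeld module $V$ over a group has a Nichols algebra $\mathcal{B}(V)$, which is a connected graded Hopf algebra in a braided category; see \cite{HS20}. Its most basic invariant is the Hilbert series $\sum_d \dim\mathcal{B}(V)_d\,t^d$. In the known finite-dimensional examples this polynomial has a striking form. Writing $(n)_t=1+t+\dots+t^{n-1}$, the Fomin--Kirillov algebras \cite{FK99,MS00} attached to the symmetric groups $S_3$, $S_4$ and $S_5$ have Hilbert series
\begin{equation}\label{eq:FK}
(2)_t^2\,(3)_t\,,\qquad (2)_t^2\,(3)_t^2\,(4)_t^2\,,\qquad (4)_t^4\,(5)_t^2\,(6)_t^4\,.
\end{equation}
The problem we address is whether all zeros of such a Hilbert series must be roots of unity.

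For braidings of diagonal type the answer follows from Kharchenko's Poincar\'e--Birkhoff--Witt theorem \cite{Kha99}. For simple Yetter--Drinfeld modules over non-abelian groups there is no comparable theorem, and factorizations like \eqref{eq:FK} have been found one example at a time. Special forms of them were taken as hypotheses in the classification results of \cite{GHV11,HLV12}. The work closest to ours is that of Lentner and Lochmann \cite{LL17}, who single out the phenomenon as unexplained and observe that it extends to graded characters. They prove this for diagonal braidings and for Nichols algebras obtained by folding, and they check further examples by computer. Classification theorems such as \cite{HV17,HMV24} lead to explicit lists under additional assumptions on the module. The factorization is also predicted by the conjecture that finite tensor categories have finitely generated cohomology \cite{EO04}, which has been verified for the first algebra in \eqref{eq:FK} in \cite{SV16}. We know of no earlier general proof.

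In this paper we answer the question affirmatively, without any classification. Let $R$ be a finite-dimensional connected graded Hopf algebra in the category of Yetter--Drinfeld modules over a group, or over a finite-dimensional Hopf algebra, and let the ground field be arbitrary. We show (in Theorem~\ref{thm:Nichols}) that
\begin{equation}\label{eq:main}
\sum_{d\geqslant 0}\dim R_d\,t^d=\prod_{n\geqslant 2}\Phi_n(t)^{e_n}
\end{equation}
for some integers $e_n\geqslant0$, where $\Phi_n$ is the $n$-th cyclotomic polynomial. We prove the corresponding statements for graded characters (in Theorem~\ref{thm:characters}) and for gradings by $\N^\theta$ (in Theorem~\ref{thm:multi}). For Nichols algebras over finite groups we also restrict the exponents $e_n$ (in Theorem~\ref{thm:divisibility}). All of these factorizations come from Theorem~\ref{thm:zerofree}, which applies in infinite dimension too: if $H=\bigoplus_{d\geqslant0}H_d$ is a graded Hopf algebra with finite-dimensional components, then
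\begin{equation}\label{eq:zerofree}
\sum_{d\geqslant0}\dim H_d\,t^d\neq0\qquad\text{for all complex $t$ with $|t|<\varrho$},
\end{equation}
where $\varrho$ is the minimum of $1$ and the radius of convergence.

Our construction is related to an idea of Carqueville and L\"uders \cite{CL25}. They treat the comparison between the identity and the double adjoint as a structure, governed by an action of $\operatorname{SO}(2)$. Even when this structure is not pivotal, it becomes so after passing to objects with a chosen trivialization, and then diagrams can be rotated. We use a similar principle one categorical level lower, namely the pivotal cover of \cite{Shi15}. The category of $H$-modules need not be pivotal, but the squared antipode identifies the regular module with its double dual. This suffices to rotate the coinvariants of $H^{\otimes\ell}$ for a prime $\ell$.

We then estimate the graded trace of the rotation in two ways. It is a trace on a space of the size of $H^{\otimes(\ell-1)}$, so it converges for $|t|<\varrho$. On the other hand, expanding the trivial module in Verma modules gives it a product form. For a Nichols algebra over a finite group, with Hilbert series $r(t)$ and with $\ell$ large, this form is simply
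\begin{equation}\label{eq:quotient}
r(t^\ell)\big/r(t)\,.
\end{equation}
A zero $t_0$ of $r$ with $|t_0|<\varrho$ thus forces $r(t_0^\ell)=0$ for all large $\ell$, which is absurd since $r(0)=1$. In general we only control the analogue of \eqref{eq:quotient} modulo $\ell$, but that is enough.

Several ingredients are borrowed. Rotations of tensor powers underlie higher Frobenius--Schur indicators \cite{KSZ06}. Their version with an object of the Drinfeld center is due to Ng and Schauenburg \cite{NS10}, and the regular module of a non-semisimple Hopf algebra is treated in \cite{KMN12,Shi15}. Comparing the trace of a rotation with a dimension modulo $\ell$ goes back to the proof of Cauchy's theorem for semisimple Hopf algebras in \cite{KSZ06}. Verma modules over non-abelian groups are studied in \cite{PV16}. Our contribution is the trace formula of Theorem~\ref{thm:trace} and its use to locate zeros.

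We do not prove the finer statement that \eqref{eq:main} can always be regrouped into factors $(n)_{t^k}$, and we do not decide which Nichols algebras are finite-dimensional.

\medskip
\noindent\textbf{Conventions.}
We work over a field $\kk$ of any characteristic. Extending scalars does not change Hilbert series, so we take $\kk$ to be algebraically closed. We write $\Delta(h)=h_1\otimes h_2$ for coproducts, $\delta(z)=z_{-1}\otimes z_0$ for left coactions, and $S$ for antipodes. The set $\N$ contains $0$, and $\Zbar\subset\C$ is the ring of algebraic integers. For standard facts about Hopf algebras we refer to \cite{Mon93,HS20}.

\section{Verma modules and rotations}
\label{sec:structures}

In this section we introduce the two constructions that enter the trace formula. After fixing notation in Section~\ref{subsec:graded}, we expand the trivial module in Verma modules in Section~\ref{subsec:Verma}, and we define the rotation in Section~\ref{subsec:rotation}.

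\subsection{Graded Hopf algebras}
\label{subsec:graded}

To treat graded characters together with Hilbert series, we carry along a second, finite grading. We fix an integer $e\geqslant1$ and $\omega\in\C$ with $\omega^e=1$. For Hilbert series alone one may take $e=1$.

\begin{definition}
For a finite-dimensional $\Z/e$-graded vector space $U=\bigoplus_\gamma U_\gamma$ we set
\[
\dim_\omega U=\sum_{\gamma\in\Z/e}\omega^\gamma\dim U_\gamma\in\Zbar .
\]
A \textsl{graded vector space} is a direct sum $\bigoplus_{d\in\N}U_d$ of finite-dimensional $\Z/e$-graded spaces. A \textsl{graded Hopf algebra} is a graded vector space with a Hopf algebra structure whose structure maps preserve both gradings.
\end{definition}

The word ``degree'' will refer to the $\N$-grading. For the rest of Sections~\ref{sec:structures} and~\ref{sec:zeros} we fix a graded Hopf algebra $H$. Then $K:=H_0$ is a finite-dimensional Hopf subalgebra, and the projection $\pi\colon H\to K$ is a Hopf algebra map. We set
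\[
R=\{h\in H\mid h_1\otimes\pi(h_2)=h\otimes1\}\,,\qquad
L=\{h\in H\mid \pi(h_1)\otimes h_2=1\otimes h\}\,.
\]
These are graded subspaces with $R_0=L_0=\kk$.

\begin{lemma}\label{lem:basic}
The antipode of $H$ is bijective, and $S^2(L_d)=L_d$. The multiplication maps $R_d\otimes K\to H_d$ and $K\otimes L_d\to H_d$ are bijective. In particular $\dim L_d=\dim R_d$.
\end{lemma}

\begin{proof}
The coradical of $H$ lies in $K$, whose antipode is bijective. By \cite[Lemma 5.2.10]{Mon93}, the identity is therefore convolution invertible as a map $H^{\mathrm{cop}}\to H$, and its convolution inverse is $S^{-1}$. The Hopf automorphism $S^2$ commutes with $\pi$, so it preserves $L_d$. Finally, $H_d$ is a right and a left Hopf module over $K$, with coinvariants $R_d$ and $L_d$, and the fundamental theorem of Hopf modules applies.
\end{proof}

We will study the series
\[
h(t)=\sum_d\dim H_d\,t^d,\qquad h_\omega(t)=\sum_d\dim_\omega H_d\,t^d,
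\]
and the series $r(t)$ and $r_\omega(t)$ defined in the same way from $R$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:hr}
h(t)=\dim K\cdot r(t)\,,\qquad h_\omega(t)=\dim_\omega K\cdot r_\omega(t)\,,\qquad r_\omega(0)=1\,.
\end{equation}
We let $\varrho$ be the minimum of $1$ and the radius of convergence of $h(t)$.

\subsection{Verma modules}
\label{subsec:Verma}

Recall that a \textsl{Yetter--Drinfeld module} over $H$ is a left module and left comodule $Z$ such that
\begin{equation}\label{eq:YD}
\delta(hz)=h_1z_{-1}S(h_3)\otimes h_2z_0\,.
\end{equation}
Let $\YD_H$ be the abelian category of Yetter--Drinfeld modules over $H$ which are graded vector spaces, with action and coaction preserving both gradings. We write $Z\langle d\rangle$ for $Z$ with all degrees raised by $d$.

Let $\YD_K$ be the category of finite-dimensional $\Z/e$-graded Yetter--Drinfeld modules over $K$. Its objects are graded modules over the finite-dimensional Drinfeld double of $K$. Hence its Grothendieck group $\Gr$ is free of finite rank, with a basis given by the simple objects. The function $\dim_\omega$ is additive on $\Gr$.

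For $Z\in\YD_H$, each $Z_d$ is an object of $\YD_K$, with the restricted action and the coaction $(\pi\otimes\id)\delta$. We obtain a class
\[
[Z]=\sum_d[Z_d]\,t^d\in\Gr[[t]]
\]
which is additive on short exact sequences.

\begin{definition}
The \textsl{Verma module} of $X\in\YD_K$ is $M(X)=H\otimes_KX\in\YD_H$. It has components $H_d\otimes_KX$, action by left multiplication, and coaction
\[
\delta(h\otimes x)=h_1x_{-1}S(h_3)\otimes(h_2\otimes x_0)\,.
\]
\end{definition}

The coaction is well-defined on the relative tensor product by \eqref{eq:YD} for $X$. By Lemma~\ref{lem:basic} we have $M(X)_d\cong R_d\otimes X$ as $\Z/e$-graded spaces, naturally in $X$, so $M$ is exact. We may thus define
\[
P(t)\in\operatorname{End}(\Gr)[[t]]\,,\qquad P(t)[X]=[M(X)]\,.
\]
Since $P(0)=\id$, this series is invertible. Writing $\kk$ for the trivial module, we set
\begin{equation}
\kappa(t):=P(t)^{-1}[\kk]\in\Gr[[t]]\,.
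\end{equation}

\begin{lemma}\label{lem:kappa}
We have $\dim_\omega\kappa(t)=1/r_\omega(t)$. If $\varrho>0$, then $\kappa(t)$ is the Taylor series of a meromorphic function on the disc $|t|<\varrho$ with values in $\Gr\otimes\C$.
\end{lemma}

\begin{proof}
The first claim follows from $\dim_\omega\circ P(t)=r_\omega(t)\dim_\omega$. In the basis of simple objects, the matrix entries of the coefficient of $t^d$ in $P(t)$ are bounded by a constant times $\dim R_d$. Thus $P(t)$ is holomorphic on the disc. Its determinant is $1$ at the origin, so its inverse is meromorphic.
\end{proof}

\begin{lemma}\label{lem:lowest}
If $Z\in\YD_H$ is concentrated in degrees $\geqslant d$, then there is an exact sequence
\[
0\longrightarrow Z'\longrightarrow M(Z_d)\langle d\rangle\longrightarrow Z\longrightarrow Z''\longrightarrow0
\]
in $\YD_H$ with $Z'$ and $Z''$ concentrated in degrees $\geqslant d+1$.
\end{lemma}

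\begin{proof}
For degree reasons $\delta(Z_d)\subset K\otimes Z_d$. By \eqref{eq:YD}, the map $h\otimes z\mapsto hz$ is then a morphism $M(Z_d)\langle d\rangle\to Z$ in $\YD_H$. It is bijective in degrees $\leqslant d$.
\end{proof}

\subsection{Rotations}
\label{subsec:rotation}

For a left $H$-module $U$ we write $U_H=\kk\otimes_HU$ for its coinvariants. Tensor products carry the diagonal action, and $H$ is a module by left multiplication.

\begin{lemma}\label{lem:coinv}
Let $U,W$ be left $H$-modules, and let $X$ be a left $K$-module.
\begin{enumerate}
\item[(i)] The space $(U\otimes W)_H$ is the quotient of $U\otimes W$ by the relations $hu\otimes w\equiv u\otimes S(h)w$.
\item[(ii)] The map $u\otimes h\mapsto S^{-1}(h)u$ induces an isomorphism $(U\otimes H)_H\cong U$.
\item[(iii)] The map $x\otimes w\mapsto(1\otimes x)\otimes w$ induces an isomorphism $(X\otimes W)_K\cong((H\otimes_KX)\otimes W)_H$.
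\item[(iv)] The map $h\otimes w\mapsto w\otimes S^2(h)$ induces an isomorphism $(H\otimes W)_H\cong(W\otimes H)_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coinvariants we have $hu\otimes w=h_1u\otimes h_2S(h_3)w\equiv u\otimes S(h)w$. Conversely, these relations give $h_1u\otimes h_2w\equiv u\otimes S(h_1)h_2w=\varepsilon(h)\,u\otimes w$. This proves (i).

In other words, $(U\otimes W)_H=W\otimes_HU$, where $W$ is a right module via $w\cdot h=S(h)w$. Part (iii) follows. So does part (ii), because $S^{-1}$ identifies the right module $W=H$ with the regular one.

For (iv), the given bijection sends $h'h\otimes w-h\otimes S(h')w$ to
\[
w\otimes S\big(S(h')\big)S^2(h)-S(h')w\otimes S^2(h)\,.
\]
As $S$ is bijective, these elements span the relations for $(W\otimes H)_H$.
\end{proof}

For $Z\in\YD_H$, the braiding $Z\otimes H\to H\otimes Z$, $z\otimes v\mapsto z_{-1}v\otimes z_0$, is $H$-linear by \eqref{eq:YD}. Its inverse is $v\otimes z\mapsto z_0\otimes S^{-1}(z_{-1})v$. We compose it with the isomorphism of Lemma~\ref{lem:coinv}(iv).

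\begin{definition}
Let $\ell$ be a prime and $Z\in\YD_H$. The \textsl{rotation} is the automorphism $E_Z$ of the graded vector space $C_\ell(Z):=(Z\otimes H^{\otimes\ell})_H$ given by
\begin{equation}\label{eq:rotation}
E_Z(z\otimes v^1\otimes\dots\otimes v^\ell)=z_0\otimes v^2\otimes\dots\otimes v^\ell\otimes S^2(z_{-1}v^1)\,.
\end{equation}
For $X\in\YD_K$, the same formula defines an automorphism $E^K_X$ of $C^K_\ell(X):=(X\otimes K^{\otimes\ell})_K$.
\end{definition}

The rotation preserves both gradings and is natural in $Z$. Lemma~\ref{lem:coinv}(ii) gives natural graded isomorphisms
\begin{equation}\label{eq:size}
C_\ell(Z)\cong Z\otimes H^{\otimes(\ell-1)},\qquad C^K_\ell(X)\cong X\otimes K^{\otimes(\ell-1)}.
\end{equation}
In particular $C_\ell$ and $C_\ell^K$ are exact functors.

\begin{remark}
The double dual of a finite-dimensional module is its twist by $S^2$, and carrying a tensor factor once around the others applies this twist. In \eqref{eq:rotation} it is undone by the isomorphism $S^2$ from the regular module to its twist. This is analogous to the chosen trivialization mentioned in the introduction. We do not need $E_Z$ to have finite order.
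\end{remark}

\section{Zeros of Hilbert series}
\label{sec:zeros}

In this section we prove \eqref{eq:zerofree}. We first define a complex-valued trace that makes sense over any ground field. We then compute it for the rotation, and we compare the result for varying primes $\ell$.

\subsection{Traces at a prime}

Let $\ell\neq\chr\kk$ be a prime. The group of complex roots of unity of $\ell$-power order is divisible. Hence there is a homomorphism $\chi_\ell$ from $\kk^\times$ to this group which is injective on the $\ell$-th roots of unity. We fix one, as well as a maximal ideal $\mathfrak{l}\subset\Zbar$ containing $\ell$.

\begin{definition}
Let $E$ be a grading-preserving automorphism of a finite-dimensional $\Z/e$-graded space $U$. We set
\[
\tr_\ell(E\mid U)=\sum_{\gamma\in\Z/e}\omega^\gamma\sum_{\lambda}\chi_\ell(\lambda)\in\Zbar\,,
\]
where $\lambda$ runs over the eigenvalues of $E$ on $U_\gamma$, counted with algebraic multiplicity.
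\end{definition}

\begin{lemma}\label{lem:traces}
\begin{enumerate}
\item[(i)] The trace $\tr_\ell$ is additive on short exact sequences and multiplicative on tensor products.
\item[(ii)] We have $|\tr_\ell(E\mid U)|\leqslant\dim U$ and $\tr_\ell(E\mid U)\equiv\dim_\omega U \bmod \mathfrak l$.
\item[(iii)] If $U=\bigoplus_{i\in\Z/\ell}U^i$ with graded subspaces such that $E(U^i)=U^{i+1}$, then $\tr_\ell(E\mid U)=0$.
\item[(iv)] Let $f$ be a graded automorphism of $W$, with eigenvalues $\lambda_1,\dots,\lambda_m$ occurring in degrees $\gamma_1,\dots,\gamma_m\in\Z/e$. Define $E_f(w^1\otimes\dots\otimes w^\ell)=w^2\otimes\dots\otimes w^\ell\otimes f(w^1)$. Then
\[
\tr_\ell(E_f\mid W^{\otimes\ell})=\sum_{i=1}^m\omega^{\ell\gamma_i}\chi_\ell(\lambda_i)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by triangularizing. Part (ii) holds because the values of $\chi_\ell$ have modulus $1$ and are congruent to $1$ modulo $\mathfrak l$.

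For (iii), let $\zeta\in\kk$ be a primitive $\ell$-th root of unity. Conjugation by the operator $\bigoplus_i\zeta^i\id_{U^i}$ turns $E$ into $\zeta E$. Thus the trace is unchanged when multiplied by $\chi_\ell(\zeta)\neq1$.

For (iv), choose a complete flag of $f$-stable graded subspaces of $W$. The tensor product filtration on $W^{\otimes\ell}$ is $E_f$-stable, so by (i) we may assume that $W$ is a sum of $f$-stable homogeneous lines. Then $W^{\otimes\ell}$ is a sum of lines indexed by words of length $\ell$ in $\{1,\dots,m\}$, and $E_f$ rotates these words. Since $\ell$ is prime, non-constant words form orbits of size $\ell$, which contribute zero by (iii). On the line of the constant word $(i,\dots,i)$, the operator $E_f$ acts by $\lambda_i$.
\end{proof}

\subsection{The trace formula}

For $Z\in\YD_H$ and $X\in\YD_K$ we set
\[
A_\ell(Z)=\sum_d\tr_\ell\big(E_Z\mid C_\ell(Z)_d\big)\,t^d\,,\qquad
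b_\ell(X)=\tr_\ell\big(E_X^K\mid C^K_\ell(X)\big)\,.
\]
Both are additive on short exact sequences. We extend $b_\ell$ linearly to $\Gr\otimes\C$, and coefficientwise to power series. By \eqref{eq:size} and Lemma~\ref{lem:traces}(ii),
\begin{equation}\label{eq:congruence}
b_\ell(w)\equiv\dim_\omega(w)\,(\dim_\omega K)^{\ell-1}\pmod{\mathfrak l}\qquad\text{for all } w\in\Gr\otimes\Zbar\,.
\end{equation}
Applying Lemma~\ref{lem:traces}(iv) to $f=S^2$ on $L_d$, we obtain a series
\begin{equation}\label{eq:s}
s_\ell(t)=\sum_d s_{\ell,d}\,t^d\,,\qquad s_{\ell,d}=\tr_\ell\big(E_{S^2}\mid L_d^{\otimes\ell}\big)\,,\qquad\text{with}\quad s_{\ell,0}=1\,,\quad|s_{\ell,d}|\leqslant\dim R_d\,.
\end{equation}
It is important that this bound does not depend on $\ell$.

\begin{proposition}\label{prop:Verma}
For $X\in\YD_K$ we have $A_\ell(M(X))=s_\ell(t^\ell)\,b_\ell(X)$.
\end{proposition}

\begin{proof}
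By Lemma~\ref{lem:coinv}(iii), and because $K$ acts in degree zero,
\[
C_\ell(M(X))\cong(X\otimes H^{\otimes\ell})_K=\bigoplus_{d_1,\dots,d_\ell}\big(X\otimes H_{d_1}\otimes\dots\otimes H_{d_\ell}\big)_K\,.
\]
The coaction on $1\otimes x\in M(X)$ is $x_{-1}\otimes(1\otimes x_0)$ with $x_{-1}\in K$. Hence the rotation is still given by \eqref{eq:rotation}, and it maps the summand of $(d_1,\dots,d_\ell)$ onto that of $(d_2,\dots,d_\ell,d_1)$. By Lemma~\ref{lem:traces}(iii), only the constant words $(d,\dots,d)$ contribute to the trace. Such a word lies in degree $\ell d$.

Now use $H_d\cong K\otimes L_d$. Here $K$ acts on the first factor only, and $S^2$ acts as $S^2\otimes S^2$. Therefore
\[
(X\otimes H_d^{\otimes\ell})_K\cong C_\ell^K(X)\otimes L_d^{\otimes\ell}\,,
\]
and the rotation corresponds to $E^K_X\otimes E_{S^2}$. Its trace is $b_\ell(X)\,s_{\ell,d}$.
\end{proof}

\begin{theorem}\label{thm:trace}
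For every $Z\in\YD_H$ we have $A_\ell(Z)=s_\ell(t^\ell)\,b_\ell\big(P(t)^{-1}[Z]\big)$ in $\C[[t]]$. In particular,
\begin{equation}\label{eq:trace}
A_\ell(\kk)=s_\ell(t^\ell)\,b_\ell\big(\kappa(t)\big)\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $D(Z)$ be the difference of the two sides. It is additive on exact sequences and satisfies $D(Z\langle d\rangle)=t^dD(Z)$. It vanishes on Verma modules by Proposition~\ref{prop:Verma}.

We show by induction on $n$ that $t^{d+n}$ divides $D(Z)$, for all $d$ and all $Z$ concentrated in degrees $\geqslant d$. This is clear for $n=0$. For the inductive step, Lemma~\ref{lem:lowest} gives $D(Z)=D(Z'')-D(Z')$ with $Z'$ and $Z''$ concentrated in degrees $\geqslant d+1$. Hence $D=0$.
\end{proof}

\subsection{Absence of zeros}

We can now prove the main result.

\begin{theorem}\label{thm:zerofree}
Let $H$ be a graded Hopf algebra with $\dim_\omega H_0\neq0$. Then $h_\omega(t)$ has no zero with $|t|<\varrho$. In particular, the Hilbert series $h(t)$ has no such zero.
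\end{theorem}

\begin{proof}
Suppose that $h_\omega(t_0)=0$ with $|t_0|<\varrho$. By \eqref{eq:hr} we have $r_\omega(t_0)=0$. We proceed in three steps.

\medskip\noindent
Step I: We extract a polar coefficient. By Lemma~\ref{lem:kappa} there is a Laurent expansion $\kappa(t)=\sum_j\kappa_j\,(t-t_0)^j$ with $\kappa_j\in\Gr\otimes\C$. The function $\dim_\omega\kappa(t)=1/r_\omega(t)$ has a pole at $t_0$. So we can fix $j<0$ such that $v:=\kappa_j$ satisfies $\dim_\omega v\neq0$. The vector $v$ does not depend on $\ell$.

\medskip\noindent
Step II: We show that $b_\ell(v)=0$ for all large primes $\ell$. By \eqref{eq:size} and Lemma~\ref{lem:traces}(ii), the coefficients of $A_\ell(\kk)$ are bounded in modulus by those of $h(t)^{\ell-1}$. Thus $A_\ell(\kk)$ is holomorphic for $|t|<\varrho$. By \eqref{eq:s}, so is $s_\ell(t^\ell)$, and
\[
\big|s_\ell(t_0^\ell)-1\big|\leqslant r\big(|t_0|^\ell\big)-1\,.
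\]
The right-hand side tends to zero as $\ell\to\infty$, because $|t_0|<1$. Hence there is $\ell_0>\chr\kk$ such that $s_\ell(t_0^\ell)\neq0$ for all primes $\ell\geqslant\ell_0$. The identity \eqref{eq:trace} holds between meromorphic functions on the disc. It shows that $b_\ell(\kappa(t))$ is holomorphic at $t_0$ for these primes, and so $b_\ell(v)=0$.

\medskip\noindent
Step III: We reduce modulo $\mathfrak l$. The equations $b_\ell(w)=0$ for $\ell\geqslant\ell_0$ are linear with algebraic coefficients. Their solution space in the finite-dimensional space $\Gr\otimes\C$ is therefore spanned by vectors in $\Gr\otimes\Zbar$. It contains $v$, so it contains some $w\in\Gr\otimes\Zbar$ with $\dim_\omega w\neq0$.

By \eqref{eq:congruence}, the non-zero algebraic integer $\dim_\omega w\cdot\dim_\omega K$ lies in a maximal ideal above $\ell$ for every prime $\ell\geqslant\ell_0$. Then all these primes divide its norm, which is impossible.
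\end{proof}

\begin{corollary}\label{cor:finite}
Let $H$ be a finite-dimensional graded Hopf algebra with $\dim_\omega H_0\neq0$. Then all zeros of the polynomial $r_\omega(t)$ are roots of unity. Moreover,
\[
\sum_d\dim H_d\,t^d=\dim H_0\cdot\prod_{n\geqslant2}\Phi_n(t)^{e_n}
\]
for some $e_n\in\N$, almost all zero.
\end{corollary}

\begin{proof}
Here $\varrho=1$. Every Galois conjugate $\omega'$ of $\omega$ satisfies $\dim_{\omega'}H_0\neq0$. By Theorem~\ref{thm:zerofree}, the polynomial $Q=\prod_{\omega'}r_{\omega'}\in\Z[t]$ has no zero in the open unit disc, and $Q(0)=1$. Its reciprocal polynomial is thus monic and integral, with all zeros non-zero and in the closed unit disc. By Kronecker's theorem these zeros are roots of unity.

For $\omega=1$ this shows that $r(t)$ is a product of cyclotomic polynomials up to sign. The factor $\Phi_1$ does not occur since $r(1)>0$, and the sign is fixed by $r(0)=1$.
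\end{proof}

\begin{remark}
Some finiteness condition in degree zero is necessary. For $n\geqslant3$, Gurevich \cite{Gur91} constructs Hecke symmetries whose exterior algebras have Hilbert series $1+nt+t^2$. These are braided Hopf algebras, and this polynomial has a zero inside the unit disc.
\end{remark}

\section{Examples and applications}

In this section we apply Theorem~\ref{thm:zerofree} to Nichols algebras. By a \textsl{connected Hopf algebra over $K$} we mean an $\N$-graded Hopf algebra $R$ in the braided category of Yetter--Drinfeld modules over $K$, with $R_0=\kk$ and finite-dimensional components. Nichols algebras of finite-dimensional modules are examples.

If $K$ is finite-dimensional, then the bosonization $H=R\#K$ is a graded Hopf algebra with $H_0=K$; see \cite{Rad85,HS20}. The subspace called $R$ in Section~\ref{subsec:graded} is the given algebra $R$, so our notation is consistent.

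\subsection{Nichols algebras}

\begin{theorem}\label{thm:Nichols}
Let $K$ be a finite-dimensional Hopf algebra or the group algebra of an arbitrary group. The Hilbert series of every finite-dimensional connected Hopf algebra over $K$ is a product of cyclotomic polynomials. In particular, this holds for all finite-dimensional Nichols algebras over $K$.
\end{theorem}

\begin{proof}
If $K$ is finite-dimensional, apply Corollary~\ref{cor:finite} to $R\#K$.

Now let $K=\kk G$. Choose a basis of $R$ which contains $1$ and is homogeneous for the gradings by $\N$ and by $G$. We may replace $G$ by the subgroup generated by the finitely many $G$-degrees of the basis vectors. Let $A\subset\kk$ be the subring generated by the structure constants of $R$, and by the matrix entries of these generators of $G$ and their inverses. It is finitely generated, so it has a finite residue field $F$.

Reduction gives a connected Hopf algebra $\overline R$ over $FG$ with the same Hilbert series. The kernel $N$ of the action of $G$ on $\overline R$ is normal and of finite index. Coarsening the $G$-grading to a $G/N$-grading does not change the braiding. Hence $\overline R$ is a connected Hopf algebra over $F[G/N]$, and the first case applies.
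\end{proof}

\begin{example}
Let $A$ be a finite-dimensional Hopf algebra whose coradical is a Hopf subalgebra, for instance a pointed one. Its coradical filtration $A_0\subset A_1\subset\cdots$ has an associated graded Hopf algebra. By Corollary~\ref{cor:finite}, all zeros of $\sum_d\dim(A_d/A_{d-1})\,t^d$ are roots of unity.
\end{example}

\begin{remark}
The minimal free resolution of $\kk$ over $R$ gives
\[
\sum_{i,d}(-1)^i\dim\operatorname{Tor}^R_i(\kk,\kk)_d\;t^d=1/r(t)\,.
\]
In the situation of Theorem~\ref{thm:Nichols}, these Euler characteristics are therefore a quasi-polynomial function of $d$ for large $d$. This is what finite generation of cohomology \cite{EO04} predicts. We make no claim about the individual Betti numbers.
\end{remark}

\subsection{Graded characters}

Let $y$ be an operator on a finite-dimensional space $U$ with $y^e=\id$, where $e$ is invertible in $\kk$. Fix primitive $e$-th roots of unity $\xi\in\kk$ and $\omega\in\C$, and let $U_\gamma$ be the eigenspace of $\xi^\gamma$. Then $\dim_\omega U$ is the Brauer character of $y$ on $U$. For $\kk=\C$ and $\xi=\omega$ it is the ordinary trace. The following explains the observations on group characters in \cite{LL17}.

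\begin{theorem}\label{thm:characters}
Let $G$ be a finite group, and let $R$ be a finite-dimensional connected Hopf algebra over $\kk G$. Let $y$ be a degree-preserving Hopf automorphism of $R\#\kk G$ whose order is finite and invertible in $\kk$. Then the graded Brauer character of $y$ on $R$ is of the form
\[
\prod_i(1-\zeta_it)\qquad\text{with roots of unity }\zeta_i\in\C\,.
\]
This applies in particular to the action on $R$ of any $g\in G$ whose order is invertible in $\kk$.
\end{theorem}

\begin{proof}
The eigenspaces of $y$ make $H=R\#\kk G$ a graded Hopf algebra in the sense of Section~\ref{subsec:graded}, and the graded Brauer character on $R$ is $r_\omega(t)$. The automorphism $y$ permutes the basis $G$ of $H_0$. Hence $\dim_\omega H_0$ is the number of its fixed points in $G$, which is at least $1$. Now apply Corollary~\ref{cor:finite}. For the last claim, let $y$ be conjugation by $g$.
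\end{proof}

\subsection{Several variables}

The Nichols algebra of a direct sum $V_1\oplus\dots\oplus V_\theta$ is graded by $\N^\theta$. Its Hilbert series then factors in the way that a root system would suggest. We write $\mathbf t^\beta=t_1^{\beta_1}\cdots t_\theta^{\beta_\theta}$ and $|\beta|=\sum_i\beta_i$.

\begin{theorem}\label{thm:multi}
Let $R$ be as in Theorem~\ref{thm:Nichols}, and suppose that its grading is refined by a grading $R=\bigoplus_{\beta\in\N^\theta}R_\beta$ of braided Hopf algebras, with $R_\beta\subset R_{|\beta|}$. Then there are integers $n_j\geqslant2$ and non-zero vectors $\beta^{(j)}\in\N^\theta$ such that
\[
r(\mathbf t):=\sum_\beta\dim R_\beta\,\mathbf t^\beta=\prod_j\Phi_{n_j}\big(\mathbf t^{\beta^{(j)}}\big)\,.
\]
\end{theorem}

\begin{proof}
The reduction in the proof of Theorem~\ref{thm:Nichols} can be carried out with an $\N^\theta$-homogeneous basis, so we may assume that $K$ is finite-dimensional.

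Let $z=(\omega^{a_1},\dots,\omega^{a_\theta})$ be a torsion point of the torus $(S^1)^\theta$, where $\omega^e=1$. Place $R_\beta\#K$ in $\Z/e$-degree $\sum_ia_i\beta_i$. Then $\dim_\omega K=\dim K$ and $r_\omega(t)=r(z_1t,\dots,z_\theta t)$. By Theorem~\ref{thm:zerofree}, this polynomial has no zero with $|t|<1$. Torsion points are dense, so Hurwitz's theorem extends the conclusion to all $z\in(S^1)^\theta$.

Since the value at $t=0$ is $1$, Jensen's formula shows that the mean of $\log|r(z_1t,\dots,z_\theta t)|$ over $|t|=1$ is zero. Averaging over $z$, the mean of $\log|r|$ over $(S^1)^\theta$ is zero. By Boyd's theorem \cite{Boy81}, an integer polynomial with this property is, up to sign and a monomial, a product of factors $\Phi_n(\mathbf t^\beta)$ with $0\neq\beta\in\Z^\theta$.

If some $\beta$ had entries of both signs, clearing denominators would produce a factor of $r$ without constant term. So we may take $\beta\in\N^\theta$. Finally $r(1,\dots,1)>0$ excludes $n=1$, and the constant term fixes the sign and the monomial.
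\end{proof}

\subsection{The cyclotomic factors}

Over a finite group, the trace formula can be evaluated exactly. This gives \eqref{eq:quotient} and restricts the factors that can occur.

\begin{theorem}\label{thm:divisibility}
Let $G$ be a finite group, and let $R$ be a finite-dimensional connected Hopf algebra over $\kk G$ which is generated by $R_1$. Let $\ell\neq\chr\kk$ be a prime not dividing $|G|$. Then $r(t)$ divides $r(t^\ell)$. Consequently the exponents in \eqref{eq:main} satisfy $e_{\ell n}\leqslant e_n$ for all $n\geqslant1$, where $e_1=0$, and $\ell$ does not divide $\dim R$.
\end{theorem}

\begin{proof}
We take $e=1$ and $H=R\#\kk G$. Note that $\chi_\ell(\lambda)=1$ whenever $\lambda^{|G|}=1$.

If $v\in R_1$ has $G$-degree $g$, then $\Delta(v)=v\otimes1+g\otimes v$, and so $S^2(v)=g^{-1}vg$. This element again has $G$-degree $g$. Since $R_1$ and $G$ generate $H$, the order of $S^2$ divides $|G|$. By Lemma~\ref{lem:traces}(iv) we get $s_\ell(t)=r(t)$.

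Next we compute $b_\ell(X)$ for $X=\bigoplus_gX_g\in\YD_{\kk G}$. The space $X\otimes(\kk G)^{\otimes\ell}$ is the sum of the subspaces $X_g\otimes g_1\otimes\dots\otimes g_\ell$, which $G$ permutes freely. The orbits are in bijection with the words $(a_1,\dots,a_\ell)\in G^\ell$ via
\[
a_i=g_i^{-1}g_{i+1}\quad(i<\ell)\,,\qquad a_\ell=g_\ell^{-1}g\,g_1\,.
\]
The rotation replaces $(g_1,\dots,g_\ell)$ by $(g_2,\dots,g_\ell,gg_1)$, so it permutes the letters $a_i$ cyclically. By Lemma~\ref{lem:traces}(iii), only constant words $(a,\dots,a)$ contribute.

The summand of such a word is represented by $X_{a^\ell}\otimes1\otimes a\otimes\dots\otimes a^{\ell-1}$. The rotation acts on it as $a^{-1}$ acts on $X_{a^\ell}$, so its trace is $\dim X_{a^\ell}$. The map $a\mapsto a^\ell$ is a bijection of $G$, and hence $b_\ell(X)=\dim X$.

By \eqref{eq:trace} and Lemma~\ref{lem:kappa} we now have $A_\ell(\kk)=r(t^\ell)/r(t)$. This is a polynomial, because $C_\ell(\kk)$ is finite-dimensional. Comparing orders of vanishing at a primitive $\ell n$-th root of unity gives $e_{\ell n}\leqslant e_n$. Thus $e_n=0$ for all powers $n$ of $\ell$. These are the only $n\geqslant2$ for which $\ell$ divides $\Phi_n(1)$, so $\ell$ does not divide $r(1)=\dim R$.
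\end{proof}

\subsection{Infinite-dimensional algebras}

We close with a consequence of Theorem~\ref{thm:zerofree} in infinite dimension.

\begin{corollary}
Let $R$ be a connected Hopf algebra over a finite-dimensional Hopf algebra. If its Hilbert series is rational and converges for $|t|<1$, then all its zeros and poles are roots of unity.
\end{corollary}

\begin{proof}
By Fatou's lemma on rational power series, $r=Q_1/Q_2$ with coprime $Q_1,Q_2\in\Z[t]$ and $Q_1(0)=Q_2(0)=1$. The polynomial $Q_2$ has no zero in the open unit disc by assumption, and $Q_1$ has none by Theorem~\ref{thm:zerofree}. Apply Kronecker's theorem to their reciprocal polynomials.
\end{proof}

\begin{example}
The Fomin--Kirillov algebra $\mathcal E_n$ over $\C$ is a connected Hopf algebra over $\C S_n$, generated in degree one \cite{MS00}. For every $n$, its Hilbert series therefore has no zero with $|t|<\varrho$. Whenever $\mathcal E_n$ is finite-dimensional, its Hilbert series is a product of cyclotomic polynomials, the graded character of every permutation has only roots of unity as zeros, and no prime larger than $n$ divides $\dim\mathcal E_n$. For $n=3,4,5$ this accounts for the roots of unity in \eqref{eq:FK} without computing the algebras.
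\end{example}

\end{document}
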